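# Simple zeros of Kubota–Leopoldt $p$-adic $L$-functions and stable lattices in Hida deformations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $p$ be an odd prime and let $\theta\ne1$ be an even Dirichlet character of order prime to $p$ with $\theta\omega^{-1}(p)\neq1$. We prove that for 100% of the characters $\chi$ of order $p$, every zero of the Iwasawa power series of $\theta\chi$ is simple. This gives the semisimplicity and the cyclicity of the corresponding Iwasawa modules after inverting $p$. We apply the result to stable lattices in residually reducible Hida deformations.

## 1. Introduction

Let $p$ be an odd prime, and regard Dirichlet characters as $\overline{\mathbf Q}_p$-valued Galois characters. Let $\omega$ be the Teichmüller character. Let $\gamma$ be the generator of the Galois group of the cyclotomic $\mathbf Z_p$-extension that corresponds to $1+p$. For an even character $\psi$ whose order is not a power of $p$, the Iwasawa power series $G_\psi(T)$ is defined by
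$$L_p(1-s,\psi)=G_\psi((1+p)^s-1).$$
By a zero of $G_\psi$ we mean a zero in the open unit disc of $\overline{\mathbf Q}_p$.

Yan [Y] bounded the number of stable lattices of a member of a residually reducible Hida family in terms of a value of $G_\psi$. The bound is attained if two Iwasawa modules are cyclic and $G_\psi$ generates a prime ideal. Behind these hypotheses lies an old problem: *are the zeros of $G_\psi$ simple?* By the main conjecture [MW, W], a positive answer implies that the corresponding Iwasawa module is semisimple and cyclic after inverting $p$.

These questions go back to Coates–Lichtenbaum [CL] and Greenberg [G1]; see also the survey [G2]. Greenberg proved semisimplicity at $T=0$ for abelian fields, and Ferrero–Greenberg [FG] proved that a trivial zero is simple. Criteria and examples are given in [JS], and random matrix predictions in [EJV, KSV]. We know of no earlier result that treats all the zeros for a set of characters of density one.

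We consider the following condition.

**(H)** $\theta$ is a nontrivial even Dirichlet character of order prime to $p$, and $\theta\omega^{-1}(p)\ne1$.

"Almost all" means outside a set of density zero, the characters being ordered by conductor.

**Theorem 1.1.** *Assume (H). For almost all Dirichlet characters $\chi$ of order $p$, every zero of $G_{\theta\chi}(T)$ is simple.*

The number of zeros tends to infinity in this family. So does the number of irreducible factors (Remark 3.5), so the theorem cannot be obtained from an irreducibility criterion.

For a number field $K$, let $X_\infty(K)$ be the unramified Iwasawa module of its cyclotomic $\mathbf Z_p$-extension. Let $K_\chi$ be the compositum of $K$ and the field of $\chi$.

**Corollary 1.2.** *Let $K$ be an imaginary abelian field of degree prime to $p$. Suppose that $\mu_p\not\subset K$ and that no prime above $p$ splits in $K/K^+$. For almost all $\chi$ of order $p$ and conductor prime to $p$, the following holds. On each odd eigenspace of $X_\infty(K_\chi)\otimes\overline{\mathbf Q}_p$ whose character does not belong to $K$, the element $\gamma$ has distinct eigenvalues. In particular, $X_\infty(K_\chi)^-\otimes\mathbf Q_p$ is semisimple if $X_\infty(K)^-\otimes\mathbf Q_p$ is.*

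For the next statement we use the setting of [Y]. Suppose that $\theta\omega^{-1}$ is ramified at $p$. Let $\mathscr F$ be an ordinary $\mathbb I$-adic eigen cusp form, with $\mathbb I$ normal, whose character $\psi=\theta\chi\omega^{-1}$ is primitive of level $Np$. Assume that its residual representation is $1\oplus\bar\psi$. For an arithmetic point $\varphi$ of weight $k_\varphi$ and wild character $\chi_{\zeta_\varphi}$, let $\mathcal L(\rho_{f_\varphi})$ be the set of isomorphism classes of stable lattices over the integers of $\operatorname{Frac}\varphi(\mathbb I)$. Let $\operatorname{ord}_\varphi$ be the normalized valuation of that field.

**Corollary 1.3.** *Assume (H). For almost all $\chi$ of order $p$ and conductor prime to $p$, the following holds for every such $\mathscr F$. Let $\mathfrak P\not\ni p$ be a height one prime with $\operatorname{tr}\rho_{\mathscr F}\equiv1+\det\rho_{\mathscr F}\bmod\mathfrak P$, and let $e$ be its ramification index over the Iwasawa algebra.*

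*(1) The number of homothety classes of stable $\mathbb I_{\mathfrak P}$-lattices lies between $2$ and $e+1$.*

*(2) If $e=1$, then for arithmetic points $\varphi$ near a point with kernel $\mathfrak P$,*
$$\sharp\mathcal L(\rho_{f_\varphi})=\operatorname{ord}_\varphi L_p(1-k_\varphi,\chi_{\zeta_\varphi}\theta\chi)+O(\operatorname{ord}_\varphi p).$$

**Remark 1.4.** We do not decide the problem for any prescribed character. Nor do we treat $p=2$, $\theta=1$ or $\theta\omega^{-1}(p)=1$.

The proof has two parts. A reduction to plane curves in characteristic $p$ shows that a multiple zero has bounded degree with high probability. We then show that the higher digits of a local presentation matrix are random enough to exclude such zeros.

The second part rests on Smith's idea of varying several primes over a grid and counting the possible lower order data [S1, S2]. Koymans–Pagano [KP] carried that idea over to class groups of cyclic fields of degree $p$. We also use moments of random cokernels, as in Wood [Wo], and an averaged Chebotarev theorem in the spirit of Lemke Oliver–Smith [LS]. We prove the versions that we need.

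**Outline.** Section 2 constructs a matrix whose determinant is divisible by $G_{\theta\chi}$ and studies the distribution of its entries. Section 3 proves the theorem and its corollaries. Section 4 gives examples.

## 2. Relation matrices, boxes of characters and Frobenius elements

We assume (H) throughout. Implied constants may depend on $p$ and $\theta$.

### 2.1. The relation matrix

Fix a primitive $p$-th root of unity $\zeta$. Put
$$\mathcal O=\mathbf Z_p[\theta,\zeta],\quad \pi=\zeta-1,\quad k=\mathcal O/\pi,\quad q=\sharp k,\quad \Lambda=\mathcal O[[T]].$$
Let $\kappa$ be the character of the cyclotomic $\mathbf Z_p$-extension with $\kappa(\gamma)=1+T$. Let $K_0$ be the field cut out by $\theta$ and $\omega$. Let $\Sigma_0$ consist of $p$, $\infty$ and the primes where $\theta$ ramifies.

The part $\chi_0$ of our character that is ramified in $\Sigma_0$ has finitely many possibilities, so we fix it. Its component at $p$ only changes the variable $T$, so we assume that this component is trivial. Put $\phi=\theta\chi_0\kappa$. From now on $\chi$ denotes the remaining part, of conductor at most $X$, and $G=G_{\theta\chi_0\chi}$.

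For each prime $\ell\le X$ with $\ell\equiv1\bmod p$ and $\ell\notin\Sigma_0$, choose a place of $\overline{\mathbf Q}$ above $\ell$. Let $x_\ell$ be an inertia element which multiplies $\ell^{1/p}$ by $\zeta$. Let $\chi_\ell$ be the character of conductor $\ell$ and order $p$ with $\chi_\ell(x_\ell)=\zeta$. Let $y_\ell$ be a Frobenius lift with $\chi_\ell(y_\ell)=1$. Local reciprocity gives, with a universal sign,
$$\chi_\ell(y_{\ell'})=\bigl(y_\ell(\ell'^{1/p})/\ell'^{1/p}\bigr)^{\pm1}\qquad(\ell'\neq\ell).\tag{1}$$
We write $\chi=\prod\chi_\ell^{\varepsilon_\ell}$ with $0<\varepsilon_\ell<p$.

Let $\Psi$ be a lift of $\bar\theta$ to a complete local ring, unramified outside a finite set $\Sigma\supset\Sigma_0$. Fix $g_0$ with $\theta(g_0)\ne1$. Every class in $H^1(G_\Sigma,M(\Psi))$ contains a unique cocycle vanishing at $g_0$. Hence this functor of $M$ is represented by the compact module $\mathcal A_\Sigma(\Psi)$ with generators $\partial g$ and relations
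$$\partial(gh)=\partial g+\Psi(g)\partial h,\qquad \partial g_0=0 .$$
Its formation commutes with base change. If $\Psi$ is unramified at $\ell$, killing $\partial x_\ell$ removes $\ell$ from $\Sigma$.

By Ferrero–Washington [FW], $\mathcal A_{\Sigma_0}(\phi)/\pi$ is finite. Choose minimal generators $\partial g_1,\dots,\partial g_r$ and a presentation matrix $B\in M_r(k[[T]])$. Then $B(0)=0$, and $\det B$ has finite valuation $\lambda$. We call $1,\dots,r$ the *base indices*.

Let $\Delta$ be the product of the groups $\mathbf Z/p$ cut out by all the $\chi_\ell$. Consider $\mathcal A$ for all these primes and for the universal twist of $\phi$ over $\Lambda[\Delta]$. By Nakayama's lemma it is a quotient of the free module with basis $[1],\dots,[r],[\ell]$, where $[i]\mapsto\partial g_i$ and $[\ell]\mapsto\partial x_\ell$. In this free module choose

- relations $b_1,\dots,b_r$ which lift the rows of $B$;
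- for each $\ell$, a preimage $a_\ell=(a_{\ell i})_i$ of $\partial y_\ell$.

We make all these *auxiliary choices* at random. The places are independent and Haar distributed. Given the places, so are the $b_i$ and $a_\ell$ in their cosets. Relation modules surject onto relation modules when we pass to a quotient ring or remove primes. So the projection of $a_\ell$ is again a Haar random preimage of $\partial y_\ell$.

The relation $y_\ell x_\ell y_\ell^{-1}=x_\ell^\ell$ in the tame quotient gives
$$(\phi\chi(y_\ell)-1)\,\partial x_\ell=(\zeta^{\varepsilon_\ell}-1)\,\partial y_\ell .$$
Let $\mathbf M$ be the square matrix over $\Lambda$, indexed by the base indices and the primes of $\chi$, with rows $\alpha_i=b_i(\chi)$ and
$$\frac{\pi}{\zeta^{\varepsilon_\ell}-1}(\phi\chi(y_\ell)-1)[\ell]-\pi a_\ell(\chi).\tag{2}$$
Its cokernel surjects onto the $\theta\chi_0\chi$-part of the $p$-ramified Iwasawa module. After inverting $p$, that part has characteristic ideal $(G)$ by the main conjecture [W, Theorem 1.3]. Thus **$G$ divides $\det\mathbf M$ in $\Lambda[1/p]$**, and it suffices to study $\det\mathbf M$.

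We say that $\ell$ has *tier* $j$ if $\theta(\ell)=1$ and $p^{j+1}\,\|\,\ell-1$. In that case put $e_\ell=p^j$ and write $\chi_0\chi(y_\ell)=\zeta^{d_\ell}$. Since $\pi^2\mid p$, the row (2) is
$$T^{e_\ell}w_\ell[\ell]+\pi\alpha_\ell,\qquad \alpha_\ell\equiv (d_\ell/\varepsilon_\ell)\kappa(y_\ell)[\ell]-a_\ell\pmod\pi,\tag{3}$$
where $w_\ell\in\Lambda^\times$ depends only on $\ell$ and $\varepsilon_\ell$. If $\theta(\ell)\neq1$, the row has the form $w_\ell[\ell]+\pi\alpha_\ell$ with $w_\ell$ a unit. We then put $e_\ell=0$ and regard $\ell$ as lying below all tiers.

**Lemma 2.1.** *Let $\Sigma$ be a set of our primes with $\theta(\ell)=1$. Then $H^1(G_{\Sigma_0\cup\Sigma},k(\theta))$ is the kernel of the rows $b_i\bmod(\pi,T)$, restricted to the base columns and the columns in $\Sigma$.*

*Proof.* The $\Sigma_0$-ramified Iwasawa module of $\theta$ has no nonzero finite submodule, so it is $\mathbf Z_p$-free. Adding $\Sigma$ extends it by $\bigoplus\Lambda/(\kappa(y_\ell)-\ell)$, after extending scalars [NSW, 11.3.2, 11.3.5]. Hence $\mathcal A_{\Sigma_0\cup\Sigma}/\pi$ has length $\lambda+\sum e_\ell$.

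The corresponding matrix $\mathbf M\bmod\pi$ is block triangular, and its cokernel has the same length. It is therefore a presentation. Its rows (3) vanish modulo $(\pi,T)$. ∎

### 2.2. Boxes

Put $n=\log\log X$, $\log H_0=\exp(n^{1/10})$ and $\log H_1=(\log H_0)^3$. A prime is *large* if it is at least $H_0$, and *small* otherwise. Divide $[H_0,\infty)$ into intervals of ratio $1+1/\log X$.

A *box* of characters is specified by the small primes, the interval and the value $e_\ell$ of each large prime, and all the exponents $\varepsilon_\ell$. Put $m_j=np^{-j}$, and let $j_1$ be the first $j$ with $m_j<j^{10}$.

**Lemma 2.2.** *Almost all $\chi$ lie in boxes with the following properties.*

*(a) All members have conductor at most $X$. There are at most $2n$ primes, the intervals are distinct, and all $e_\ell\le n^2$.*

*(b) At most $n^{1/5}$ primes can lie below $H_1$, and these have $e_\ell\le n^{1/2}$.*

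*(c) For $j<j_1$, each of the tiers $j$ and $j+1$ contains $\gg m_j$ primes above $H_1$, and the tiers $\geq j$ contain $\ll m_j$ primes. The tiers $\ge j_1$ contain at most $j_1^{11}$ primes.*

*Proof.* The number of characters is asymptotic to a positive multiple of $X$, by the Wiener–Ikehara theorem. So $\ell$ divides the conductor with probability $\ll1/\ell$, and $\ell\ell'$ divides it with probability $\ll1/\ell\ell'$. First moments and the Brun–Titchmarsh inequality give (b), the last assertion of (c), and the last two assertions of (a).

For a set $\mathcal P$ of primes put $\mu=\sum_{\ell\in\mathcal P}(p-1)/\ell$. The mean value bound for multiplicative functions [HT, Theorem 01] gives
$$\mathbf E\,z^{\sharp\{\text{primes of }\chi\text{ in }\mathcal P\}}\ll e^{(z-1)\mu}\qquad(1/2\le z\le2).$$
For the sets in (c) we have $\mu\asymp m_j$, by Siegel–Walfisz and Brun–Titchmarsh. Each count therefore fails with probability exponentially small in $m_j$, and these probabilities sum to $o(1)$. The bound $2n$ follows in the same way.

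A box with at most $2n$ primes that crosses $X$ contains only conductors $(1+o(1))X$. Such boxes contribute $o(X)$ characters. ∎

We fix such a box. Its large primes are independent and uniformly distributed in their ranges. Probabilities refer to these primes and to the auxiliary choices, and all estimates are uniform in the box.

### 2.3. An averaged Chebotarev theorem

Put $D=\exp((\log n)^{100})$ and $\eta=\exp(-n^5)$. Call a Galois $p$-extension $E/K_0$ *admissible* if it has degree at most $D$ and is ramified only above $\Sigma_0$ and at most $n^2$ primes $\le X$.

Fix one of our intervals $\mathcal I$, with left end $H$. Let $\mathcal S$ be the set of degree one primes of $K_0$ with norm in $\mathcal I$. Then $\sharp\mathcal S\ge\eta H$. Call an irreducible character $\varrho$ of an admissible extension *bad* if
$$\Bigl|\sum_{\mathfrak l\in\mathcal S}\varrho(\mathrm{Frob}_{\mathfrak l})\Bigr|\geq\eta\,\sharp\mathcal S,$$
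where ramified primes are omitted.

**Lemma 2.3.** *For $H_0\le y\le 2X$, at most $y^{1/10}$ bad characters are ramified only above primes $\le y$.*

*Proof.* Let $R$ be their number, and let $A$ be a sufficiently large fixed power of $D$. The discriminants involved are at most $y^A$. Extend $\varrho$ completely multiplicatively to ideals, with value $0$ at ramified primes and at primes of norm $\le D^{10}$.

The Dirichlet series of $\varrho\bar\varrho'$ is $L(s,\varrho\otimes\bar\varrho')$ times a function bounded by $e^A$ on $\operatorname{Re}s\ge3/4$. For $\varrho\ne\varrho'$, this $L$-function is a product of entire Hecke $L$-functions, because $p$-groups are monomial. Mellin inversion and the convexity bound give
$$\sum_{\mathfrak n}\varrho\bar\varrho'(\mathfrak n)e^{-\mathrm N\mathfrak n/N}\ll N^{3/4}y^A .$$
For $\varrho=\varrho'$, Rankin's trick bounds the sum by $N(\log N)^A$.

Take $m=\lceil 8A\log y/\log H\rceil$ and $N=(2H)^m$. Apply the duality principle to the $m$-th powers of the sums over $\mathcal S$. The squares of their coefficients sum to at most $m!\,(\sharp\mathcal S)^m$. We obtain
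$$R\,(\eta^3/2m)^m\ll(\log N)^A+R\,H^{-m/8}.$$
The last term can be absorbed into the left side. Hence $\log R\ll An+n^5m=o(\log y)$. ∎

Call a prime *exceptional* for $\mathcal I$ if it is the largest prime above which some bad character ramifies. A given large prime of the box is exceptional for $\mathcal I$ with probability at most $H_0^{-1/2}$.

**Corollary 2.4.** *Let $\ell$ be a random prime of tier $j$ in $\mathcal I$, with a random place. Let $E\supset\mu_{p^{j+2}}$ be admissible, with no large exceptional prime ramified in it. Let $\Xi$ be a character of a subgroup $\mathcal N\subset\operatorname{Gal}(E/K_0(\mu_{p^{j+2}}))$ which is ramified above a large prime. If a function $f$ on $\operatorname{Gal}(E/K_0)$ satisfies $|f|\le1$ and $f(hg)=\Xi(h)f(g)$ for $h\in\mathcal N$, then $|\mathbf Ef(y_\ell)|\le\eta^{1/2}$.*

*Proof.* Multiply $f$ by the indicator function of the tier, and average over conjugation. The result is a combination of irreducible characters whose restrictions to $\mathcal N$ contain $\Xi$. These ramify above a large prime, so they are not bad. The mean is thus $\ll p^jD\eta$. ∎

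### 2.4. The entries modulo $\pi$

Fix $j$. Let $I$ consist of the base indices and the primes of tier $\ge j$. Let $I_0\subset I$ consist of the base indices and the small primes. For $j<j_1$ we have $\sharp I_0\le r+m_j^{2/5}$. Let $I_1$ consist of the base indices and the primes of tier $j+1$ above $H_1$.

**Lemma 2.5.** *With probability $1-o(1)$, for every $j<j_1$, both the $I_1\times I_0$ block and the $I_0\times I_1$ block of $(\alpha_{ii'})\bmod(\pi,T)$ have rank $\sharp I_0$.*

*Proof.* Consider the classes in $H^1(\mathbf Q,k(\theta))$ and $H^1(\mathbf Q,k(\omega\theta^{-1}))$ which are unramified outside $\Sigma_0\cup I_0$. There are $\ll q^{\sharp I_0}$ of them. A nonzero class stays nonzero over $K_0(\mu_{p^{j+3}})$.

By the effective Chebotarev theorem [LO], such a class is nonzero at each prime of $I_1$ with probability at least $1/2$. That theorem applies because the fields have degree $n^{O(1)}$ and logarithmic discriminant at most $n^{O(1)}\log H_0$. An exceptional zero would come from a quadratic subfield [St], and these all lie in the fixed field $K_0$. So, outside an event of probability exponentially small in $m_j$, every nonzero class is detected by a prime of $I_1$.

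By Lemma 2.1, the kernel of the first block consists of undetected classes. It is therefore zero.

The kernel of the second block consists of the classes in $H^1(\mathbf Q,k(\theta))$ which are unramified outside $\Sigma_0\cup I_1$ and locally trivial at the primes of $I_0$. The dual Selmer group vanishes, by the detection just proved. By (H), the local $H^2$ vanishes at every finite place of $\Sigma_0$. The Greenberg–Wiles formula [NSW, 8.7.9] now gives the dimension $\sharp I_1-\sharp I_0$. ∎

Put $R_J=k[T]/T^J$. A *label* of a large prime $\ell\in I$ is a function of $\ell$ and the auxiliary choices with at most $e^n$ values. We always include in the label the images in $R_J$ of $w_\ell$, of $a_{\ell\ell}$, and of the entries that link $\ell$ with $I_0$.

**Proposition 2.6.** *Let $J\le\min(p^j,(\log n)^{41})$. Given the labels and all the $d_\ell$, the entries $a_{\ell\ell'}\in R_J$ for distinct large $\ell,\ell'\in I$ are nearly independent and uniform. More precisely, for fixed auxiliary choices, replace these entries by independent uniform variables. The joint law then changes by a total variation distance whose mean is at most $e^{-n}$.*

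*Proof.* There are at most $\exp(n^3)$ label values and Fourier characters to consider. Fix all primes except two. It suffices to bound by $\exp(-n^4)$ the mean of
$$\sup_{|g|,|g'|\le1}\bigl|\mathbf E_{\ell,\ell'}\,g(\ell)g'(\ell')\Phi(\ell,\ell')\bigr|,\qquad \Phi=\xi(a_{\ell\ell'})\,\xi'(a_{\ell'\ell})\,\chi_{\ell'}(y_\ell)^a\chi_\ell(y_{\ell'})^b .$$
Here $\xi\neq1$ and $\xi'$ are additive characters of $R_J$.

Let $M=R_J(\phi)$ and let $M^*$ be its Tate dual. Both are trivial modules at the primes of $I$. The local pairing there is $\pm(c(x)c^*(y)-c(y)c^*(x))$. Sort the primes into classes according to the values of $H^1(G_{\Sigma_0},M)$ and $H^1(G_{\Sigma_0},M^*)$ at Frobenius.

Fix a reference prime $\ell_0$ in each class. For any other $\ell$ in that class, Poitou–Tate duality provides an $M$-valued cocycle $c_\ell$, unramified outside $\Sigma_0\cup\{\ell,\ell_0\}$, with $c_\ell(x_\ell)=1=-c_\ell(x_{\ell_0})$. Put $c_{\ell_0}=0$. Refine the classes of $\ell'$ by the values $c_{\ell'}(g_i)$ and $a_{\ell' i}$ for $1\le i\le r$. The number of classes is at most $D$.

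Restrict to a pair of classes and apply the Cauchy–Schwarz inequality in $\ell$. We must then estimate the sum over one class of $\Phi(\ell,\ell')\overline{\Phi(\ell,\ell'')}$, where $\ell'$ and $\ell''$ lie in the same refined class. We may assume that they are distinct and not exceptional for the interval of $\ell$.

With $c=c_{\ell'}-c_{\ell''}$ we have
$$a_{\ell\ell'}-a_{\ell\ell''}=c(y_\ell).$$
Duality also provides an $M^*$-valued class $c^*$, locally trivial at $\Sigma_0$ and ramified only at $\ell',\ell''$, with $c^*(x_{\ell'})=1=-c^*(x_{\ell''})$. The reciprocity law for $c_\ell\cup c^*$ gives
$$(a_{\ell'\ell}-a_{\ell''\ell})-(a_{\ell'\ell_0}-a_{\ell''\ell_0})=c_\ell(y_{\ell'})-c_\ell(y_{\ell''})=\pm\bigl(c^*(y_\ell)-c^*(y_{\ell_0})\bigr).$$

By (1), the summand is therefore a constant times $\Xi(y_\ell)$, for a character $\Xi$ of the absolute Galois group of $K_0(\mu_{p^{j+1}})$. It is the product of $\xi\circ c$, $(\xi'\circ c^*)^{\pm1}$, a Dirichlet character and a Kummer character. Under the prime-to-$p$ group $\operatorname{Gal}(K_0/\mathbf Q)$, the first factor lies in nontrivial even eigenspaces. The others lie in odd or trivial eigenspaces. Since $\xi\circ c$ ramifies above $\ell'$, so does $\Xi$.

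The fields involved have degree at most $n^{O(1)}q^{O(J^2)}\le D$. Corollary 2.4 bounds the normalized sum after averaging over the places of the primes $\ell$. These places are independent, so the variance of the normalized sum is at most $H_0^{-1/2}$. This proves the required bound. ∎

Below we compute with exactly uniform entries and assume the conclusion of Lemma 2.5. This is needed for $O(\log n)$ tiers, so the total error is $o(1)$.

## 3. Proof of Theorem 1.1 and its corollaries

### 3.1. The curve attached to a tier

Let $N_j$, $N_{\ge j}$ and $N_{>j}$ count the primes in the indicated tiers. Form the $I\times I$ matrix over $k[[T]][Y_0,Y_1]$ whose rows are $Y_0w_\ell[\ell]+Y_1\alpha_\ell$ for $\ell$ of tier $j$, and $\alpha_i$ otherwise. Its determinant $F_j(Y_0,Y_1)$ is a binary form of degree $N_j$.

Let $\mathbb O$ be the valuation ring of an algebraic closure of $k((T))$, with $v(T)=1$. The *slope* of an irreducible distinguished polynomial $P\neq T$ is $\sigma=\operatorname{ord}_p\pi/\operatorname{ord}_p t$, where $t$ is a root of $P$. Let $\mathbf M^\sigma$ be obtained by dividing row $\ell$ by $T^{e_\ell}$ if $e_\ell<\sigma$, and by $\pi$ otherwise.

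**Lemma 3.1.** *Suppose that $P^2\mid\det\mathbf M$. Then there is $\Pi\in\mathbb O$ with $v(\Pi)=\sigma$ and the following property. Reduce the $w_\ell$ and $\alpha_i$ modulo $\pi$, and substitute $\Pi(1+\epsilon)$ for the remaining $\pi$ in $\mathbf M^\sigma$. Then the determinant vanishes in $(\mathbb O/\Pi)[\epsilon]/(\epsilon^2)$.*

*Proof.* Give $T^a\pi^b$ the weight $a+b\sigma$. This defines a Gauss valuation on $\Lambda[1/\pi T]$. Let $\Lambda_\sigma$ be the subring of elements of nonnegative valuation. Then $\Lambda_\sigma/\pi$ is the $k$-algebra spanned by the monomials of weight $\geq0$, modulo those of weight $\ge\sigma$. So for every $\Pi$ of valuation $\sigma$, the substitution defines a ring homomorphism on $\Lambda_\sigma$.

The element $P/T^{\deg P}$ has valuation $0$ and contains at least two monomials of weight $0$. By the Newton polygon, we can choose $\Pi$ so that its image is a multiple of $\epsilon$. Its square then maps to zero, and its square divides $\det\mathbf M^\sigma$ in $\Lambda_\sigma$. ∎

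Suppose that $2p^{j-1}\le\sigma\le2p^j$ and $J\le p^{j-1}$. Modulo $T^J$, the rows of lower tier become $w_\ell[\ell]$, and the rows of higher tier become $\alpha_\ell$. Put $f=F_j(Y,1)$ if $\sigma\le p^j$, and $f=F_j(1,Y)$ otherwise. Lemma 3.1 gives $y\in\mathbb O$ with
$$f(y)\equiv yf'(y)\equiv0\pmod{T^J},\qquad v(y)=|\sigma-p^j|.\tag{4}$$

Suppose that $F_j\not\equiv0\bmod T$. For a closed point $\mathfrak x$ of $\mathbf P^1_k$, let $f_{\mathfrak x}$ be the monic Hensel factor of $F_j$ at $\mathfrak x$, and let $s_j(\mathfrak x)$ be its degree. We use the coordinate $Y_0/Y_1$ at finite points and $Y_1/Y_0$ at $\infty$.

**Lemma 3.2.** *Let $j<j_1$, and let $J=1$ or $J=j^6\le p^j$. Let $\mathcal W$ be a set of monic polynomials of degree $s$ over $R_J$. Let $\operatorname{vol}\mathcal W$ be the proportion of matrices in $M_s(R_J)$ whose characteristic polynomial lies in $\mathcal W$.*

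*(1) The probability that $f_{\mathfrak x}\in\mathcal W$ for some finite $\mathfrak x$ is $\ll\operatorname{vol}\mathcal W$.*

*(2) For $s\le m_j^{1/3}$ the same holds at $\infty$, and $\mathbf P(s_j(\infty)\ge s)\ll q^{-s}$.*

*(3) $\mathbf P(F_j\equiv0\bmod T)\ll q^{-m_j^{1/3}}$.*

*Proof.* Let $\mathcal M=R_J^s$, and let $(Y_0,Y_1)$ act on it as $(A,1)$ or $(1,A)$ for a matrix $A$. For $v'\in\mathcal M^I$, put $v_i=Y_1v'_i$ in tier $j$ and $v_i=v'_i$ elsewhere. Consider the system
$$Y_0w_iv_i'+\alpha_i\cdot v=0\quad(i\text{ of tier }j),\qquad \alpha_i\cdot v=0\quad(\text{other }i).\tag{5}$$
Its determinant is $F_j$. We claim that the expected number of solutions whose coordinates generate $\mathcal M$ over $R_J$ is $O(1)$.

By the first block of Lemma 2.5, the large $v_i$ of such a solution already generate $\mathcal M$. By the second block, the equations indexed by $I_0$ determine $\sharp I_0$ of the coordinates in $I_1$. This leaves $N$ free coordinates, where $N$ is the number of large primes in $I$.

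Call a large index *essential* if the other large $v_i$ do not generate $\mathcal M$. The large equations are independent. Each holds with probability at most $1/\sharp\mathcal M$, or $q^J/\sharp\mathcal M$ if its index is essential. So we must bound the mean of $q^{J\cdot\sharp\{\text{essential indices}\}}$ over the free coordinates.

A set $C$ of essential indices gives $\sharp C$ independent linear forms on $\mathcal M/T$ which vanish on all the large $v_i$ outside $C$ and have prescribed values on $C$. Suppose that $N'$ of the large $v_i$ are free and uniform. Then this event has probability at most $q^{(s-N')\sharp C}$. The mean is thus at most $(1+q^{J+s-N'})^N$.

In the finite chart we may assume $s\le N_j$, and we have $N'\ge N_{\ge j}-2\sharp I_0$. At infinity we have $N'\ge N_{>j}-2\sharp I_0$. In both cases $N'-s-J\gg m_j\gg N$. This proves the claim.

Now let $F_j\not\equiv0\bmod T$. The transpose of (5) presents a sheaf on $\mathbf P^1_{R_J}$:
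$$0\to\mathscr O(-1)^I\to\mathscr O^{N_j}\oplus\mathscr O(-1)^{\sharp I-N_j}\to\mathscr G\to0 .$$
Hence $H^0(\mathscr G)$ is free over $R_J$ on the generators of tier $j$. Its summand at $\mathfrak x$ is free, and the coordinate acts on it with characteristic polynomial $f_{\mathfrak x}$.

Each of the $\gg q^{Js^2}$ bases of this summand gives a different pair $(A,v')$. Summing the claim over $A$ proves (1) and the first part of (2). For the second part, take $J=1$ and use a quotient of dimension $s$. Nilpotent matrices have proportion $q^{-s}$.

For (3), take $J=1$, and let $\mathcal M=k[A]$ be a field of degree $s=\lfloor m_j^{1/3}\rfloor$. If $F_j\equiv0$, then (5) has a nonzero solution in the finite chart. Let $V$ be the $k$-span of its coordinates.

The case $V=\mathcal M$ has probability $\ll q^{-s}$, by the claim and scaling. If $V\neq\mathcal M$, the coordinates of tier $j$ lie in the proper subspace $V\cap A^{-1}V$ of $V$. There are at most $q^{s^2}$ subspaces $V$, and at most $s$ essential indices. The same count then bounds the probability by $q^{s^2+s-N_j+\sharp I_0}$. ∎

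Call $\mathfrak x$ *critical* if it is $0$, $\infty$ or a multiple point of $F_j\bmod T$. A given power of an irreducible polynomial, of total degree $s$, is the characteristic polynomial of a proportion $\ll q^{-s}$ of $M_s(k)$ [R]. There are $\ll q^{s/2}$ proper powers of degree $s$. Hence
$$\mathbf P\bigl(s_j(\mathfrak x)\ge s\text{ for some critical }\mathfrak x\bigr)\ll q^{-s/2}\qquad(j<j_1,\ s\le m_j^{1/3}).\tag{6}$$

### 3.2. Multiple zeros have bounded degree

**Lemma 3.3.** *Let a polynomial over $k((T))$ in $m$ variables have degree at most $\delta$ in each variable, and a coefficient of valuation at most $g$. Its value at a random point of $k[[T]]^m$ has valuation greater than $g+m\delta K$ with probability at most $m\delta q^{-K}$.*

*Proof.* For $m=1$, factor the polynomial. The point must be congruent to one of its roots modulo $T^K$. The general case follows by induction on $m$. ∎

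**Proposition 3.4.** *For every $\varepsilon>0$ there is $C$ such that, with probability at least $1-\varepsilon-o(1)$, every repeated irreducible distinguished factor of $\det\mathbf M$ has degree at most $C$.*

*Proof.* Let $j_0$ be a large constant, and let $P\ne T$ be a repeated factor of slope $\sigma$. We first exclude the ranges $2p^{j-1}\le\sigma\le2p^j$ with $j\ge j_0$.

*Step 1: $j_0\le j<j_1$.* Take $J=j^6$. By Lemma 3.2 and (6), we may assume that $F_j\not\equiv0\bmod T$ and that $s_j(\mathfrak x)\le j$ at all critical points.

The point $y$ of (4) reduces to a critical point $\mathfrak x$, and
$$f_{\mathfrak x}(0)\operatorname{Disc}f_{\mathfrak x}=\pm\operatorname{Res}(f_{\mathfrak x},Yf_{\mathfrak x}')\equiv0\pmod{T^J}.$$
Apply Lemma 3.3 with $K=j$ to the product of the determinant and the discriminant of an $s\times s$ matrix, and then apply Lemma 3.2. The total probability for this $j$ is $\ll q^{-j/2}$. The sum over $j\ge j_0$ is small.

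*Step 2: $j\ge j_1$.* Take $J=j^{40}$. If $N_{\ge j}=0$, then $F_j=\det B$ and (4) is impossible. Otherwise $I$ contains at most $j^{11}$ primes, all of them large.

Eliminate the base block over $k((T))$. This takes out the factor $\det B$ and replaces $\alpha$ by a matrix $\alpha'$ with entries in $T^{-\lambda}k[[T]]$. Its off-diagonal entries are translates of our uniform variables.

Regard $F_j(0,1)$, $F_j(1,0)$ and $\operatorname{Disc}F_j$ as polynomials in these variables. Each is homogeneous in $\alpha'$. So, up to a power of $\det B$, its top degree part is the same expression for a generic matrix with zero diagonal. That expression is nonzero modulo $T$ in the following cases.

- For $F_j(0,1)$ if $N_{\ge j}\ne1$, and for $F_j(1,0)$ if $N_{>j}\ne1$. A cyclic permutation matrix shows this.
- For $\operatorname{Disc}F_j$ if $N_j\geq 2$. In tier $j$ use $2\times2$ blocks over $\bar k$ with distinct nonzero eigenvalues, and at most one zero block of size one. On the higher tiers use a cyclic permutation. If $N_{>j}=1$, pair that prime with a prime of tier $j$ instead, which contributes a simple root at $\infty$.

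By Lemma 3.3 with $K=j$, all these quantities have valuation less than $J/2$, except with probability $j^{O(1)}q^{-j}$.

If $v(y)\ge J/2$, then (4) gives $f(0)\equiv0\bmod T^{J/2}$. Otherwise it gives $f(y)\equiv f'(y)\equiv0\bmod T^{J/2}$. In that case $\operatorname{Disc}F_j$ vanishes modulo $T^{J/2}$ if $N_j\ge2$, and $F_j$ itself does if $N_j\le1$.

Only the following situation remains. The highest tier consists of a single prime $*$, and $\sigma\ge e+K$, where $e$ is the next largest $e_\ell$ and now $K=j_1$. Note that $e\ge p^{j_1}$ by Lemma 2.2.

*Step 3: the highest prime.* Put $\Pi_\epsilon=\Pi(1+\epsilon)$. In Lemma 3.1, eliminate the base block and then every prime other than $*$. Before normalization, the remaining entry is
$$T^{e_*}w_*+\Pi_\epsilon\alpha'_{**}+\Pi_\epsilon^2T^{-e}\bigl(\beta+O(T^{K-3\lambda})\bigr),\qquad \beta=-\sum_{e_\ell=e}\alpha'_{*\ell}\alpha'_{\ell*}/w_\ell .$$
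Write it as $h_0+\epsilon h_1$. Then
$$h_0-h_1=T^{e_*}w_*-\Pi^2T^{-e}\beta_1,\qquad h_1=\Pi\alpha'_{**}+2\Pi^2T^{-e}\beta_2,$$
with $\beta_1\equiv\beta_2\equiv\beta\bmod T^{K-3\lambda}$. By Lemma 3.1, both expressions have valuation at least $\sigma-\lambda+\min(\sigma,e_*)$.

If $\sigma>e_*$, the first expression has valuation $e_*$, which is a contradiction. If $\sigma\le e_*$, we can absorb the errors into $\beta_1$ and $\beta_2$, so that both expressions vanish. We then get
$$\beta_2^2/\beta_1=\beta_*,\qquad\text{where }\ \beta_*=(\alpha'_{**})^2T^{e-e_*}/4w_* .$$
Hence $\beta\equiv0$ or $\beta\equiv\beta_*$ modulo $T^{K-3\lambda}$.

For fixed auxiliary choices, $\beta_*$ depends only on the prime $*$ and on $d_*$. It matters only if $v(\beta_*)\ge-2\lambda$. So we may include $\beta_*\bmod T^K$ in the label, for each value of $d_*$. Lemma 3.3, applied to one pair of variables $a_{*\ell},a_{\ell*}$, shows that each of the two congruences has probability $o(1)$.

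*Step 4: bounded slopes.* By Lemma 3.2 and (6), we may assume for all $j\le j_0$ that $F_j\not\equiv0\bmod T$, and that the sum of $s_j(\mathfrak x)$ over the critical points is bounded.

The initial form of $\det\mathbf M$ for the slope $p^j$ is a power of $T$ times a nonzero constant times $\pi^{N_{\ge j}}\bar F_j(T^{p^j}/\pi,1)$, where $\bar F_j=F_j\bmod T$. We read off three facts about the Newton polygon.

- The part with $p^{j-1}<\sigma<p^j$ has height $s_{j-1}(\infty)+s_j(0)$.
- Exactly $s_0(0)$ zeros have $\sigma<1$, counting those at $T=0$.
- If $P$ has slope $p^j$, its height is at most the sum of $s_j(\mathfrak x)$ over the multiple points.

The degree of $P$ is $\sigma$ times its height, so it is bounded. ∎

**Remark 3.5.** For fixed $j$, the form $\bar F_j$ has roots other than $0$ and $\infty$ with probability tending to one. Moreover $G$ and $\det\mathbf M$ both have $\lambda+\sum e_\ell$ zeros, by the main conjecture and the length computation in Lemma 2.1. So for almost all $\chi$, the series $G$ has zeros of each slope $1,p,\dots,p^j$.

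### 3.3. The matrix on a small disc

Fix the ring of integers $\mathcal O'$ of a finite extension of $\operatorname{Frac}\mathcal O$, and an element $T_0$ of its maximal ideal. Put $R=\mathcal O'[[t]]$, with maximal ideal $\mathfrak m$, and substitute $T=T_0+\pi t$.

Let $j$ be minimal with $\pi\mid T^{p^j}$ in $R$. Divide the rows of tier $\ge j$ by $\pi$, and the lower rows by $T^{e_\ell}$. We again call the result $\mathbf M$. It has entries in $R$. Its reduction is defined over $k'=k(\bar a)$, where $\bar a=T^{p^j}/\pi\bmod\mathfrak m$. The lower rows reduce to $w_\ell[\ell]$.

The corank $c$ of $\mathbf M\bmod\mathfrak m$ is at most the multiplicity of $\bar a$ in $\bar F_j$. By (6) it is bounded outside an event of arbitrarily small probability. We fix $c\ge1$.

Write $P\mathbf MQ=\operatorname{diag}(\mathbf S,1)$, where $\mathbf S\in M_c(\mathfrak m)$, and $P,Q$ are invertible with reductions over $k'$. Let $u_i\in k'^c$ be the $i$-th column of the first $c$ rows of $\bar P$. Let $v_i\in k'^c$ be the $i$-th row of the first $c$ columns of $\bar Q$.

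The triple $(\mathbf S,(u_i),(v_i))$ is unique up to the left and right actions of $\{g\in\mathrm{GL}_c(R):\bar g\in\mathrm{GL}_c(k')\}$. We choose it Haar randomly in its orbit. Passing to a Schur complement does not change $\mathbf S$, or the $u_i$ and $v_i$ at the remaining indices. For $h\ge1$, adding $\pi^h\Theta$ to the matrix has the effect
$$\mathbf S\longmapsto\mathbf S+\pi^h\sum_{i,i'}\Theta_{ii'}\,u_iv_{i'}\pmod{\pi^h\mathfrak m}.\tag{7}$$

**Lemma 3.6.** *Outside an event of probability $o(1)$, if the corank is $c$, then the pairs $(u_\ell,v_\ell)$ for the large primes of tier $j+1$ take each value in $k'^c\times k'^c$ with frequency $(\sharp k')^{-2c}+o(1)$.*

*Proof.* Let $U$ and $V$ be the $k$-spans of the $u_i$ and the $v_i$ over the $N$ large primes of $I$. Fix $U$, $V$ and candidate vectors $(u_i,v_i)_{i\in I}$. Choose a bounded set of large indices whose vectors span both spaces.

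Expose last the entries that link this set with the other large primes. This shows that the left and right kernel equations hold with probability $\ll(\sharp U\,\sharp V)^{-N}$.

Now count the candidates that fail to be equidistributed in $U\times V$, to a fixed tolerance, in tier $j$ or in tier $j+1$. Their number is at most $(\sharp U\,\sharp V)^N e^{-\delta n+O(\sharp I_0)}$ for some $\delta>0$. So equidistribution holds in both tiers with probability $1-o(1)$.

By Lemma 2.5, the coordinates in $I_0$ also lie in $U$ and $V$. The kernel equations in tier $j$ then give $\bar aU\subset U$ and $\bar aV\subset V$. So $U$ and $V$ are $k'$-spaces containing all the coordinates. Therefore $U=V=k'^c$. ∎

### 3.4. The higher digits

Take a sequence of boxes with $X\to\infty$. Let $\nu$ be a weak limit of the laws of $\mathbf S$ on the event that the corank is $c$. It is a finite measure on the compact group $M_c(R)$.

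**Proposition 3.7.** *For every $h\ge1$, the image of $\nu$ in $M_c(R/\pi^h\mathfrak m)$ is invariant under translation by $\pi^hM_c(k')$.*

*Proof.* Fix an open ideal $\mathfrak a$ with $\pi^h\mathfrak m\subset\mathfrak a\subset\mathfrak m$. Fix a matrix $\mathbf S_1$ modulo $\mathfrak a$, a column $u\in k'^c$ and a row $v\in k'^c$.

Select $h+2$ positions of large primes of tier $j+1$ in the box, and call their primes $x,z_0,\dots,z_h$. Let $\mathcal E$ be the event that the corank is $c$ and
$$(u_x,v_x)=(u,0),\qquad(u_{z_0},v_{z_0})=(0,v),\qquad(u_{z_i},v_{z_i})=(0,0)\quad(i\ge1).$$
For a given matrix, average over the Haar choice of Section 3.3 and put
$$f=\mathbf P(\mathcal E,\ \mathbf S\equiv\mathbf S_1)-\mathbf P(\mathcal E,\ \mathbf S\equiv\mathbf S_1+\pi^huv).$$
We show that $\mathbf Ef\to0$, uniformly in the positions. Averaging over the positions and using Lemma 3.6 then proves the proposition.

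Call the indices other than $x,z_0,\dots,z_h$ *fixed*. By (7), the function $f$ has two properties.

(A) It is unchanged if we add a multiple of $\pi^h$ to an entry whose row is one of $z_0,\dots,z_h$, or whose column is one of $x,z_1,\dots,z_h$.

(B) If we add $\pi^h\tau$ to the entry $(x,z_0)$ and average over $\tau\in k$, the result is zero.

*Step 1: the grid.* Condition on the fixed primes and on all places outside the interval of $x$. The *class* of a variable prime $z$ is the vector $(\chi_z(y_\ell))_{\ell\text{ fixed}}$.

Let $L$ be a large constant. Replace each $z_i$ by a set $Z_i$ of $L$ independent samples from its class, and put $Z=Z_0\times\dots\times Z_h$. Then $\mathbf Ef$ is the expectation of the average of $f$ over $Z$. With probability $1-o(1)$, the samples are distinct, and none of them and no large fixed prime is exceptional for the interval of $x$.

Once the class of $x$ is given, $\phi\chi(y_\ell)$ is constant on the grid for each fixed $\ell$. Let $\Delta'$ be the factor of $\Delta$ belonging to $x$ and the samples. All the matrices on the grid are then submatrices of specializations of one matrix over the local ring $R[\Delta']$. The only exception is the diagonal term of (2) at the variable primes, which we add afterwards.

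Eliminate a maximal invertible submatrix of the fixed block, over $R[\Delta']$. If more than $c+h+2$ fixed rows remain, then $f=0$. Otherwise we obtain matrices $\mathbf N(z)$, for $z\in Z$, of bounded size.

Write $R[\Delta']$ in terms of variables $W_\ell$, each a group generator minus $1$, chosen so that $W_\ell$ specializes to $\pi$ if $\ell$ occurs and to $0$ otherwise. Each element of $R[\Delta']$ then defines a function on $Z$ of the form
$$\sum_{A\subset\{0,\dots,h\}}\pi^{\sharp A}g_A(z_A),\tag{8}$$
where $g_A$ depends only on the coordinates in $A$.

*Step 2: the lower order data.* Condition also on the projections of the fixed rows and the sampled rows in which $x$ is removed. We count the possibilities for the following data modulo $\mathfrak a$, as $x$ varies in its class.

- In an entry outside row $x$ and column $x$, the part that depends on $x$ is $\pi$ times a sum (8). Record its terms with $\sharp A\le h-2$.
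- In an entry in row $x$ or column $x$, record the terms with $\sharp A\le h-1$.
- In an entry whose row is fixed or $x$, and whose column is fixed or $z_0$, also record the terms of order $\pi^h$. Omit only the term $A=\{1,\dots,h\}$ of the entry $(x,z_0)$.
- Record the diagonal terms of the variable primes. They are determined by $\kappa(y_x)$ to bounded precision and by $O(L)$ residue symbols.

Each term in the first three items depends on at most $h$ of the $h+1$ grid coordinates, even when its row and column are counted. So the data take at most $\exp(O(L^h))$ values.

Write the omitted term as $\pi^h\tau(z)$, with $\tau(z)\in R/\mathfrak m$. By (A), the value $f(z)$ is determined by the recorded data and by $\tau(z)$.

*Step 3: the omitted term.* Let $\Delta''$ be the factor of $\Delta$ belonging to $Z_1\cup\dots\cup Z_h$. Let $\bar a_x$ be the projection of $a_x$ to the free $k[\Delta'']$-module on the fixed and sampled indices. The class of $x$ and the vector $\bar a_x$ determine $\tau$.

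Adding $b\,W_{z_1}\cdots W_{z_h}[z_0]$ to $\bar a_x$, with $b\in k$, subtracts $b$ from $\tau(z)$ and leaves the other values of $\tau$ unchanged. We claim that the joint law of the class and $\bar a_x$ is within $o(1)$ of a law invariant under all these translations.

Take a Fourier character which is nontrivial on the translations. The vector $\bar a_x$ is a uniform preimage of $\partial y_x$. So the mean of the character is zero unless its component $\xi$ on the free module kills the relations.

In the remaining case, (1) shows that the character equals $\xi(\partial y_x)$ times a Kummer character of the fixed primes evaluated at $y_x$. This function transforms by a character $\Xi$ under the subgroup fixing $K_0(\mu_{p^{j+3}})$ and the field of $\Delta''$. The images under $\partial$ of the conjugates of $x_{z_0}$ span $k[\Delta'']\partial x_{z_0}$ over $\mathbf F_p$. Hence $\Xi$ ramifies above some $z_0\in Z_0$.

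The field involved has degree bounded in terms of $L$, $h$ and $j$. Corollary 2.4 bounds the mean by $\eta^{1/2}$. There are only $\exp(O_L(n))$ Fourier characters, so the claim follows.

*Step 4: concentration.* We may now assume that the $\tau(z)$ are independent and uniform in given cosets of $k$. Fix one value of the recorded data. By (B) and Hoeffding's inequality, the grid average of $f$ exceeds $\delta$ in absolute value with probability at most $2\exp(-\delta^2L^{h+1}/2)$. A union bound over the data gives
$$\limsup_{X\to\infty}|\mathbf Ef|\le\delta+2\exp\bigl(O(L^h)-\delta^2L^{h+1}/2\bigr).$$
Let $L\to\infty$, and then let $\delta\to0$. ∎

### 3.5. Proof of Theorem 1.1

Let $\mathcal Z\subset M_c(R)$ be the set of $\mathbf S$ for which $\det\mathbf S$ and its derivative have a common zero in the maximal ideal of $\mathcal O'$. It is closed.

**Lemma 3.8.** *We have $\nu(\mathcal Z)=0$.*

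*Proof.* Normalize valuations so that $\pi$ has valuation $1$. Let $\mathbf S\in\mathcal Z$ with $\det\mathbf S\ne0$, and let $t_1$ be a zero of order $\mu\ge2$. There are primitive vectors $u,v$ over $\mathcal O'$ with
$$u\mathbf S(t_1)=0,\qquad\mathbf S(t_1)v=0,\qquad u\mathbf S'(t_1)v=0.$$
In corank one this is Jacobi's formula. In higher corank the last equation is a single linear condition on $v$.

Fix $\mu$, the rank of $\mathbf S(t_1)$, and the reductions $\bar u,\bar v$. Fix a bound $K$ for the valuations of $(\det\mathbf S)^{(\mu)}(t_1)$ and of some nonzero minor of $\mathbf S(t_1)$ of maximal size. Fix also $t_1\bmod\pi^{K+1}$. The matrices that admit these data form a compact set $\mathcal Y$, and there are countably many such sets.

Suppose that $\mathbf S$ and $\tilde{\mathbf S}=\mathbf S+\pi^h\Theta$ both lie in $\mathcal Y$, with zeros $t_1$ and $\tilde t_1$, and that $h>3K$. Since $t_1$ is a simple zero of $(\det\mathbf S)^{(\mu-1)}$, the difference $\tilde t_1-t_1$ has valuation at least $h-K$. Thus
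$$\tilde{\mathbf S}(\tilde t_1)-\mathbf S(t_1)\equiv\pi^h\Theta(t_1)+(\tilde t_1-t_1)\mathbf S'(t_1)\pmod{\pi^{2h-2K}}.$$
The two matrices on the left have the same rank. Taking a Schur complement gives $u(\tilde{\mathbf S}(\tilde t_1)-\mathbf S(t_1))v\equiv0\bmod\pi^{2h-3K}$. Therefore
$$\bar u\,\bar\Theta\,\bar v=0.\tag{9}$$
The matrices with $\det\mathbf S=0$ are covered by compact sets with the same property. For these, take $t_1=0$ and omit the conditions on derivatives.

Choose a matrix unit $E$ with $\bar uE\bar v\ne0$. By (9), the set $\mathcal Y+\pi^hM_c(\mathfrak m)$ is disjoint from its translate by $\pi^hE$. The two sets have the same measure, by Proposition 3.7. Hence
$$\nu\bigl(\mathcal Y+\pi^{h+1}M_c(R)\bigr)\le\tfrac12\,\nu\bigl(\mathcal Y+\pi^hM_c(R)\bigr)\qquad(h>3K).$$
It follows that $\nu(\mathcal Y)=0$. ∎

*Proof of Theorem 1.1.* Fix $\varepsilon>0$. A local field of characteristic zero has finitely many extensions of bounded degree. So by Proposition 3.4, outside probability $\varepsilon+o(1)$, all multiple zeros of $\det\mathbf M$ lie in one fixed ring $\mathcal O'$.

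Finitely many of the discs of Section 3.3 cover the maximal ideal of $\mathcal O'$. Outside a further probability $\varepsilon+o(1)$, the coranks on these discs are bounded. For each disc and each corank, the probability that $\mathbf S\in\mathcal Z$ tends to zero, because $\mathcal Z$ is closed and is null for every limit measure.

Hence $G$ has a multiple zero with probability at most $2\varepsilon+o(1)$, uniformly in the box. This event does not depend on the auxiliary choices. Lemma 2.2 completes the proof. ∎

### 3.6. Proofs of the corollaries

*Proof of Corollary 1.2.* Let $\psi$ be an odd character of $K$. The hypotheses give $\psi\ne\omega$ and $\psi(p)\ne1$, so $\theta=\omega\psi^{-1}$ satisfies (H). By the main conjecture, the characteristic polynomial of $\gamma-1$ on the $\psi\chi^i$-eigenspace is the distinguished polynomial of
$$G_{\theta\chi^{-i}}\bigl((1+p)(1+T)^{-1}-1\bigr).$$
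Apply Theorem 1.1 for the finitely many $\psi$ and for $0<i<p$. ∎

*Proof of Corollary 1.3.* Take $\chi$ as in Theorem 1.1. Let $\hat G\in\mathbb I$ be the element that interpolates $L_p(1-k_\varphi,\chi_{\zeta_\varphi}\theta\chi)$. It is obtained from $G_{\theta\chi}$ by a linear change of variable.

We use the Ribet–Wiles argument in the basis of [Y, §3.2]. Thus $\rho_{\mathscr F}=\begin{pmatrix}a&b\\c&d\end{pmatrix}$, the entry $b$ vanishes on the decomposition group at $p$, and $a$ is unramified there. Let $\mathfrak J\subset\mathfrak P$ be the reducibility ideal.

The character $a\bmod\mathfrak J\mathbb I_{\mathfrak P}$ is trivial modulo $\mathfrak P$, so its image is torsion-free. It is unramified at $p$, so it is trivial by class field theory.

Over the field cut out by $\det\rho_{\mathscr F}$, the entry $b$ defines a homomorphism whose values generate a free module of rank one over $\mathbb I_{\mathfrak P}/\mathfrak J\mathbb I_{\mathfrak P}$. This homomorphism is unramified at $p$. It is also unramified at the primes dividing $N$, because inertia there acts on the module through a nontrivial character of finite order.

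The main conjecture now gives $\hat G\in\mathfrak J\mathbb I_{\mathfrak P}$. Since the zeros are simple,
$$1\le\operatorname{ord}_{\mathfrak P}\mathfrak J\le\operatorname{ord}_{\mathfrak P}\hat G=e.$$
The number of homothety classes of stable lattices is $\operatorname{ord}_{\mathfrak P}\mathfrak J+1$ [BG]. This proves (1).

If $e=1$, there is $s\notin\mathfrak P$ with $s\mathfrak J\subset(\hat G)$ and $s\hat G\in\mathfrak J$. The $p$-adic valuation of $\varphi(s)$ is constant near the given point. So (2) follows from the formula $\sharp\mathcal L(\rho_{f_\varphi})=\operatorname{ord}_\varphi\varphi(\mathfrak J)+1$ of [Y, §3.2]. ∎

## 4. Examples

1. Let $p=691$ and $\theta=\omega^{12}$. The series $G_\theta$ has a single zero, at which the Hida family of Ramanujan's cusp form meets the Eisenstein family. For $\chi$ of order $691$ and conductor prime to $691$, the series $G_{\theta\chi}$ has $1+\sum_\ell e_\ell$ zeros, where $\ell$ runs over the primes of the conductor. For almost all $\chi$ these zeros are distinct. The theorem applies in the same way to every nontrivial even power of $\omega$, for every $p\ge5$.

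2. Let $p=3$ and $K=\mathbf Q(i)$. The prime $3$ is inert in $K$ and $K$ has class number one, so $X_\infty(K)=0$. By Corollary 1.2, the module $X_\infty(F(i))^-\otimes\mathbf Q_3$ is semisimple for almost all cyclic cubic fields $F$ unramified at $3$.

## References

[BG] J. Bellaïche, P. Graftieaux, Représentations sur un anneau de valuation discrète complet, *Math. Ann.* 334 (2006).

[CL] J. Coates, S. Lichtenbaum, On $l$-adic zeta functions, *Ann. of Math.* 98 (1973).

[EJV] J. Ellenberg, S. Jain, A. Venkatesh, Modeling $\lambda$-invariants by $p$-adic random matrices, *Comm. Pure Appl. Math.* 64 (2011).

[FG] B. Ferrero, R. Greenberg, On the behavior of $p$-adic $L$-functions at $s=0$, *Invent. Math.* 50 (1978).

[FW] B. Ferrero, L. Washington, The Iwasawa invariant $\mu_p$ vanishes for abelian number fields, *Ann. of Math.* 109 (1979).

[G1] R. Greenberg, On a certain $l$-adic representation, *Invent. Math.* 21 (1973).

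[G2] R. Greenberg, Iwasawa theory – past and present, *Adv. Stud. Pure Math.* 30 (2001).

[HT] R. Hall, G. Tenenbaum, *Divisors*, Cambridge University Press, 1988.

[JS] J.-F. Jaulent, J. Sands, Sur quelques modules d'Iwasawa semi-simples, *Compositio Math.* 99 (1995).

[KP] P. Koymans, C. Pagano, On the distribution of $\mathrm{Cl}(K)[l^\infty]$ for degree $l$ cyclic fields, arXiv:1812.06884.

[KSV] H. Knospe, J. Shen, R. Van Peski, Refined random matrix conjectures for zeros of $p$-adic $L$-functions, arXiv:2611.17706.

[LO] J. Lagarias, A. Odlyzko, Effective versions of the Chebotarev density theorem, in *Algebraic Number Fields*, Academic Press, 1977.

[LS] R. Lemke Oliver, A. Smith, Faithful Artin induction and the Chebotarev density theorem, preprint, 2024.

[MW] B. Mazur, A. Wiles, Class fields of abelian extensions of $\mathbf Q$, *Invent. Math.* 76 (1984).

[NSW] J. Neukirch, A. Schmidt, K. Wingberg, *Cohomology of Number Fields*, 2nd ed., Springer, 2008.

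[R] I. Reiner, On the number of matrices with given characteristic polynomial, *Illinois J. Math.* 5 (1961).

[S1] A. Smith, $2^\infty$-Selmer groups, $2^\infty$-class groups, and Goldfeld's conjecture, arXiv:1702.02325.

[S2] A. Smith, The distribution of $\ell^\infty$-Selmer groups in degree $\ell$ twist families I, arXiv:2207.05674.

[St] H. Stark, Some effective cases of the Brauer–Siegel theorem, *Invent. Math.* 23 (1974).

[W] A. Wiles, The Iwasawa conjecture for totally real fields, *Ann. of Math.* 131 (1990).

[Wo] M. M. Wood, Random integral matrices and the Cohen–Lenstra heuristics, *Amer. J. Math.* 141 (2019).

[Y] D. Yan, Stable lattices in modular Galois representations and Hida deformation, arXiv preprint, 2018.
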